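\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\newenvironment{proof}{\noindent {\it Proof.~~}\ }{\  \rule{1mm}{2mm}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\R}{{\mathbb R}}

\begin{document}
\title{On the size of spheres and balls of relations without short cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma=(V,E)$ be a reflexive relation with finite degrees, whose directed cycles other than loops have length at least $2k-1$. We show that some $v\in V$ satisfies
$$|\Gamma^k(v)|\ge 1+k(|\Gamma(v)|-1).$$

Hamidoune obtained this bound for point-transitive relations. Here neither symmetry nor regularity is assumed. The case $k=2$ is the recently proved second neighbourhood conjecture. The case $k=3$ settles, for girth $5$, both Seymour's conjecture on the size of balls and the conjecture of Behzad, Chartrand and Wall.
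\end{abstract}

\section{Introduction}

Consider a finite loopless directed graph of girth $g$. Behzad, Chartrand and Wall \cite{BCW} conjectured in 1970 that it has at least $1+r(g-1)$ vertices if all its indegrees and outdegrees equal $r$. Caccetta and H\"aggkvist \cite{CH} conjectured in 1978 that it is enough for the outdegrees to be at least $r$. Hamidoune \cite{H81} proved both statements for vertex-transitive graphs. The first of them would follow from a local conjecture of Seymour, which we quote in the language of relations used in \cite{H06}.

\begin{conj}[Seymour]\label{conj}
If $\Gamma=(V,E)$ is a finite reflexive relation whose loopless part has finite girth $g$, then $|\Gamma^{g-2}(v)|\ge 1+(g-2)(|\Gamma(v)|-1)$ for some $v\in V$.
\end{conj}

The main theorem of \cite{H06} says that a point-transitive reflexive relation with $\Gamma^j(v)\cap\Gamma^-(v)=\{v\}$ satisfies
\begin{equation}\label{sphere}
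|\Gamma^j(v)\setminus\Gamma^{j-1}(v)|\ge|\Gamma(v)|-1 .
\end{equation}
Summing over $j$ gives Conjecture \ref{conj} for such relations. Later work of Mader and of Hamidoune weakened the hypothesis to $\Gamma^{j-1}(v)\cap\Gamma^-(v)=\{v\}$ and allowed locally finite relations; see \cite{H08,H09}. These results all require transitivity.

Without transitivity, the existence of a vertex satisfying (\ref{sphere}) for $j=2$, when $g\ge3$, is Seymour's second neighbourhood conjecture. It was proved in 2026 by OpenAI \cite{OAI}, and a shorter proof is due to Bourneuf, Charbit, Coulomb and Thomass\'e \cite{BCCT}. This gives the case $g=4$ of Conjecture \ref{conj} and of the Behzad--Chartrand--Wall conjecture. We know of no earlier proof of the conjectured bound for balls of a radius $k\ge 3$ in general relations, even if the girth is assumed large in terms of $k$.

We prove that (\ref{sphere}) holds on average, at a suitable vertex, in any relation of large enough girth:

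\medskip
{\it Let $\Gamma=(V,E)$ be a reflexive relation with finite degrees whose loopless part has girth at least $2k-1$, and let $\mu_2\ge\cdots\ge\mu_k\ge0$ be integers. Then there is $v\in V$ with
$$\sum_{j=2}^k\mu_j\,|\Gamma^j(v)\setminus\Gamma^{j-1}(v)|\ge(\mu_2+\cdots+\mu_k)(|\Gamma(v)|-1).$$
In particular, there is $v\in V$ with $|\Gamma^k(v)|\ge1+k(|\Gamma(v)|-1)$.}
\medskip

Powers of directed cycles give equality. The result implies Conjecture \ref{conj} and the Behzad--Chartrand--Wall conjecture for $g=5$. For every girth, it also gives the Caccetta--H\"aggkvist bound with transitivity replaced by a numerical condition on the balls of at most two radii.

The result has two limitations. It reaches the radii $k\le(g+1)/2$, so Conjecture \ref{conj} is not settled here for $g\ge6$. Also, the weights must be nonincreasing, so we do not obtain (\ref{sphere}) for a single sphere of radius $j\ge3$; that would follow from a conjecture of Lim \cite{Lim}.

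The proof builds on the work done for radius $2$. Section 3 adapts an arc-deletion argument of Seacrest \cite{Sea}, sharpened in \cite[Lemma 2.2]{OAI}. The lemma of Section 4 is taken from \cite{OAI}. The idea of an extremal choice of one set for each vertex also comes from \cite{OAI}, and we use it in a form close to that of \cite{BCCT}. The new ingredients are a weighted boundary $\varphi$, which decreases at each step in a minimal counterexample, and Lemma \ref{shift}, which prunes at several radii at once.

\section{Terminology}

A {\em relation} is a pair $\Gamma=(V,E)$ with $V\neq\emptyset$ and $E\subset V\times V$. The elements of $E$ are its {\em arcs}. The {\em image} of $x\in V$ is $\Gamma(x)=\{y:(x,y)\in E\}$, and $\Gamma(X)$ is the union of the images of the elements of $X$. The {\em degree} of $x$ is $|\Gamma(x)|$, and $\Gamma$ is {\em regular} if all degrees are equal. Reversing the arcs gives the relation $\Gamma^-$. We put $\Delta=\{(x,x):x\in V\}$ and call $\Gamma$ {\em reflexive} if $\Delta\subset E$.

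When $V$ is fixed, we identify a relation $P$ on $V$ with its set of arcs, so that $|P|=\sum_x|P(x)|$. The composition $FP$ is defined by $(FP)(x)=F(P(x))$. Powers are taken for this product, with $\Gamma^0=\Delta$.

Let $\Gamma$ be reflexive. We call $\Gamma^j(v)$ the {\em ball} and $\Gamma^j(v)\setminus\Gamma^{j-1}(v)$ the {\em sphere} of radius $j$ at $v$. A {\em cycle} is a directed cycle of length at least $2$. The {\em girth} $g$ is the least length of a cycle, or $\infty$ if there is none. Thus
\begin{equation}\label{girth}
\Gamma^a\cap(\Gamma^b)^-=\Delta\qquad\mbox{whenever } a+b<g .
\end{equation}

\section{Boundaries}

Fix $k\ge2$ and integers $\mu_2\ge\cdots\ge\mu_k\ge0$. Let $\Gamma=(V,E)$ be a reflexive relation with finite degrees. For a finite set $X\subset V$, write $\partial_j(X)=\Gamma^j(X)\setminus X$ and $\partial=\partial_1$. Put
$$f_\Gamma(X)=\sum_{j=2}^k\mu_j\Big(|\Gamma^j(X)\setminus\Gamma^{j-1}(X)|-|\partial(X)|\Big),
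\qquad
\varphi(X)=\sum_{j=2}^k\mu_j\,|\partial_{j-1}(X)| .$$
Since $|\partial_{j-1}(\Gamma(X))|-|\partial_{j-1}(X)|=|\Gamma^j(X)\setminus\Gamma^{j-1}(X)|-|\partial(X)|$, we have
\begin{equation}\label{diff}
f_\Gamma(X)=\varphi(\Gamma(X))-\varphi(X).
\end{equation}
With $\mu_{k+1}=0$ and $\lambda_j=\mu_j-\mu_{j+1}\ge0$, summation by parts gives
\begin{equation}\label{parts}
f_\Gamma(X)=\sum_{j=2}^k\lambda_j\Big(|\partial_j(X)|-j\,|\partial(X)|\Big).
\end{equation}

We call $\Gamma$ {\em deficient} if $f_\Gamma(v)<0$ for every $v\in V$. The next proposition passes from single vertices to sets.

\begin{proposition}\label{reduce}
Every deficient relation contains a finite deficient relation in which
\begin{equation}\label{decrease}
\varphi(\Gamma(X))<\varphi(X)\quad\mbox{for every finite } X \mbox{ with } \partial(X)\neq\emptyset .
\end{equation}
\end{proposition}

\begin{proof}
Consider the deficient reflexive subrelations of $\Gamma$ on $V$. The value of $f$ at $v$ in a subrelation depends only on which arcs starting in $\Gamma^{k-1}(v)$ are present, and there are finitely many such arcs. Hence the intersection of a chain of deficient subrelations is deficient. By Zorn's Lemma, we may assume that $\Gamma$ is minimal.

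We show that (\ref{decrease}) holds. By (\ref{diff}), its failure gives a finite $X$ with $\partial(X)\ne\emptyset$ and $f_\Gamma(X)\ge0$. For $Y\subset\partial(X)$, put
$$h(Y)=\sum_{j=2}^k\lambda_j\Big(|\Gamma^{j-1}(Y)\setminus X|-j\,|Y|\Big).$$
A walk leaving $X$ passes through $\partial(X)$, so $\partial_j(X)=\Gamma^{j-1}(\partial(X))\setminus X$. By (\ref{parts}), $h(\partial(X))=f_\Gamma(X)\ge0=h(\emptyset)$. Therefore $h$ attains its minimum at some $Y\neq\partial(X)$.

Let $\Theta$ be obtained from $\Gamma$ by deleting the arcs from $X$ to $\partial(X)\setminus Y$. It is a proper reflexive subrelation. If $v\notin X$, then $\Theta(v)=\Gamma(v)$ and $\Theta^j(v)\subset\Gamma^j(v)$, so $f_\Theta(v)\le f_\Gamma(v)$ by (\ref{parts}).

Now let $v\in X$, and put $T=\Gamma(v)\setminus\Theta(v)\subset\partial(X)\setminus Y$. A walk of $\Theta$ can leave $X$ only through $Y$, so $\Theta^j(v)\subset X\cup\Gamma^{j-1}(Y)$. On the other hand, $\Gamma^{j-1}(T)\subset\Gamma^j(v)$. Hence
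$$|\Gamma^j(v)|-|\Theta^j(v)|\ge|\Gamma^{j-1}(Y\cup T)\setminus X|-|\Gamma^{j-1}(Y)\setminus X| .$$
The degree of $v$ has dropped by $|T|$, so (\ref{parts}) gives
$$f_\Gamma(v)-f_\Theta(v)\ge h(Y\cup T)-h(Y)\ge0 .$$
Thus $\Theta$ is deficient, contrary to the minimality of $\Gamma$. This proves (\ref{decrease}).

Take any $v\in V$. The nonnegative integers $\varphi(\Gamma^t(v))$ cannot decrease forever, so some finite set $W=\Gamma^t(v)$ has $\partial(W)=\emptyset$. Restricting $\Gamma$ to $W$ changes the image of no subset of $W$, and gives the required relation.
\end{proof}

\section{Pruning}

Let $F,R,C$ be arbitrary relations on a finite set $U$. We say that $(x,y)\in R$ {\em clashes} with $(z,w)\in C$ if $z\in F(y)$ and $x\in F(w)$. As we run over all clashes, the pairs $(x,z)$ form the set
$$Z=FR\cap(FC)^-,$$
and the pairs $(w,y)$ form a set that we denote by $H$.

\begin{lemma}[{\cite[Lemma 3.1]{OAI}}]\label{prune}
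There are $R'\subset R$ and $C'\subset C$, containing all the members of $R$ and of $C$ respectively that occur in no clash, such that $FR'\cap(FC')^-=\emptyset$ and
$$|R\setminus R'|+|C\setminus C'|\le|H|+\big|Z\setminus\big(FR'\cup(FC')^-\big)\big| .$$
\end{lemma}

For completeness we give a proof. It rests on the same four linear maps as the one in \cite{OAI}. Let $(t_{yz})$ be a real matrix indexed by $U\times U$, whose entries are algebraically independent for $(y,z)\in F$ and zero elsewhere. The rank of any submatrix is the largest size of a matching in its support \cite{Edm}. By the defect form of Hall's Theorem, the kernel of any submatrix, or of its transpose, therefore has dimension
\begin{equation}\label{defect}
\max_K\big(|K|-\nu(K)\big).
\end{equation}
Here $K$ runs over the sets of columns, and $\nu(K)$ is the number of rows with a nonzero entry in $K$. Formula (\ref{defect}) extends to block diagonal matrices with such blocks.

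\medskip
\begin{proof}
For $\xi\in\R^R$ and $\eta\in\R^C$, extended by zero to $U\times U$, define $M\xi,N\eta\in\R^Z$ and $M'\xi,N'\eta\in\R^H$ by
$$\begin{array}{ll}
(M\xi)(x,z)=\sum_y t_{yz}\,\xi(x,y),\qquad &(N\eta)(x,z)=\sum_w t_{wx}\,\eta(z,w),\\[4pt]
(M'\xi)(w,y)=\sum_x t_{wx}\,\xi(x,y), &(N'\eta)(w,y)=\sum_z t_{yz}\,\eta(z,w).
\end{array}$$
Both $\langle M\xi,N\eta\rangle$ and $\langle M'\xi,N'\eta\rangle$ equal the sum of $t_{yz}t_{wx}\xi(x,y)\eta(z,w)$ over all clashes. So the vectors $(M\xi,-M'\xi)$ and the vectors $(N\eta,N'\eta)$ form orthogonal subspaces of $\R^Z\oplus\R^H$. Counting dimensions,
\begin{equation}\label{dim}
\dim\ker M+\dim(\ker N\cap\ker N')\ge|R|+|C|-|Z|-|H| .
\end{equation}

Choose $R'\subset R$ maximizing $|R'|-|Z\cap FR'|$. The matrix of $M$ has one diagonal block for each $x$, so this maximum is $\dim\ker M$ by (\ref{defect}). Let $C_0$ be the set of members of $C$ that clash with no member of $R'$.

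We claim that every $\eta\in\ker N'$ is supported on $C_0$. Fix $x,w$ with $x\in F(w)$, and put
$$Y=R'(x),\qquad W=\{z\in F(Y):(z,w)\in C\}.$$
Note that $\{x\}\times W\subset Z\cap FR'$. For $K\subset W$, at least $|K|$ elements $y\in Y$ satisfy $F(y)\cap K\ne\emptyset$, since otherwise deleting the corresponding pairs $(x,y)$ would improve $R'$. By (\ref{defect}), the matrix $(t_{yz})_{y\in Y,\,z\in W}$ has trivial kernel. For $y\in Y$, the sum $\sum_{z\in W}t_{yz}\eta(z,w)$ equals $(N'\eta)(w,y)=0$ if $(w,y)\in H$. If $(w,y)\notin H$, all its coefficients $t_{yz}$ vanish. Hence $\eta(z,w)=0$ for all $z\in W$. Every member of $C\setminus C_0$ is such a pair $(z,w)$ for some $x$, and the claim follows.

Choose $C'\subset C_0$ maximizing $|C'|-|Z\cap(FC')^-|$. The matrix of $N$ has one diagonal block for each $z$. By (\ref{defect}), this maximum is the dimension of $\ker N\cap\R^{C_0}$, which contains $\ker N\cap\ker N'$ by the claim. Now (\ref{dim}) gives
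$$|R\setminus R'|+|C\setminus C'|\le|H|+|Z|-|Z\cap FR'|-|Z\cap(FC')^-| .$$
As $C'\subset C_0$, the sets $FR'$ and $(FC')^-$ are disjoint, and this is the stated inequality. Finally, a member of $R$ or $C$ that occurs in no clash contributes nothing to $Z\cap FR'$ or $Z\cap(FC')^-$, so the maximizing sets contain it.
\end{proof}

\section{Balls}

Put $c=k-1$ and $m=\mu_2+\cdots+\mu_k$, and suppose $m>0$. Take a set $I$ of size $m$ and a function $\ell:I\to\{1,\ldots,c\}$ that takes the value $j-1$ exactly $\mu_j$ times. For a finite reflexive relation $\Gamma=(V,E)$ and $a\in I$, write $\Gamma_a=\Gamma^{\ell(a)}$. For a relation $P$ on $V$, put
$$\varphi(P)=\sum_{x\in V}\varphi(P(x))=\sum_{a\in I}\big(|\Gamma_aP|-|P|\big).$$
A pair $(P,Q)$ of relations on $V$ is {\em admissible} if $\Gamma^c\subset P$, $\Gamma^c\subset Q$ and $P\cap Q^-=\Delta$.

\begin{lemma}\label{shift}
Let $\Gamma$ be a finite reflexive relation of girth greater than $2c$, and let $(P,Q)$ be admissible. There are reflexive relations $P_a,Q_a$, for $a\in I$, such that every pair $(\Gamma_aP_a,\Gamma_aQ_a)$ is admissible and
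$$\sum_{a\in I}\big(\varphi(P_a)+\varphi(Q_a)\big)\le m\big(\varphi(P)+\varphi(Q)\big).$$
\end{lemma}

\begin{proof}
Put $n=|V|$. For $a,b\in I$, define
$$R_a=\{(x,y):x\notin\Gamma_a(Q(y))\},\qquad C_b=\{(z,w):z\notin\Gamma_b(P(w))\}.$$
These relations are disjoint from $\Delta$, and
\begin{equation}\label{sizes}
\sum_a|R_a|=mn^2-m|Q|-\varphi(Q),\qquad\sum_b|C_b|=mn^2-m|P|-\varphi(P).
\end{equation}

{\bf Step 1}. We first check that
\begin{equation}\label{contain}
\Gamma^{c-\ell(a)}\setminus\Delta\subset R_a,\qquad\Gamma^{c-\ell(b)}\setminus\Delta\subset C_b,
\end{equation}
and that
\begin{equation}\label{safe}
\Gamma_b\Gamma^{c-\ell(a)}\cap(\Gamma_aC_b)^-=\emptyset,\qquad
\Gamma_bR_a\cap(\Gamma_a\Gamma^{c-\ell(b)})^-=\emptyset .
\end{equation}
By symmetry, it is enough to treat the first statement of each line. Let $y\in\Gamma^{c-\ell(a)}(x)$. For every $w$ with $x\in\Gamma_a(w)$, we have $y\in\Gamma^c(w)\subset P(w)$.

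If $(x,y)\notin R_a$, then some such $w$ lies in $Q(y)$. Admissibility forces $w=y$, and then $x=y$ by (\ref{girth}). This proves (\ref{contain}). Next, if $z\in\Gamma_b(y)$, then $z\in\Gamma_b(P(w))$ for every such $w$, that is, $(z,w)\notin C_b$. This proves (\ref{safe}).

\medskip
{\bf Step 2}. We apply Lemma \ref{prune} on $U=V\times I$, with
$$\begin{array}{l}
F=\{((y,e),(z,b)):z\in\Gamma_b(y)\},\\[2pt]
R=\{((x,a),(y,e)):(x,y)\in R_a\},\\[2pt]
C=\{((z,b),(w,e)):(z,w)\in C_b\},
\end{array}$$
where $a,b,e$ range over $I$. The index $e$ only makes $m$ copies of each pair. Copies of $(x,y)\in R_a$ and $(z,w)\in C_b$ clash exactly when $z\in\Gamma_b(y)$ and $x\in\Gamma_a(w)$. Hence $Z$ is the disjoint union, over $(a,b)\in I\times I$, of copies of the sets
$$Z_{ab}=\Gamma_bR_a\cap(\Gamma_aC_b)^- .$$
In a clash, the definition of $C_b$ gives $y\notin P(w)$, and that of $R_a$ gives $w\notin Q(y)$. Thus $(w,y)\notin P\cup Q^-$, and so
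\begin{equation}\label{H}
|H|\le m^2\big(n^2+n-|P|-|Q|\big).
\end{equation}

If Lemma \ref{prune} retains one copy of a pair, we may retain all $m$ copies, since this changes neither $FR'$ nor $FC'$. We obtain relations $R'_a\subset R_a$ and $C'_b\subset C_b$ with
\begin{equation}\label{disjoint}
\Gamma_bR'_a\cap(\Gamma_aC'_b)^-=\emptyset\qquad\mbox{for all } a,b\in I,
\end{equation}
and
\begin{equation}\label{cost}
m\sum_a|R_a\setminus R'_a|+m\sum_b|C_b\setminus C'_b|\le|H|+\sum_{a,b}u_{ab},
\end{equation}
where $u_{ab}=|Z_{ab}\setminus(\Gamma_bR'_a\cup(\Gamma_aC'_b)^-)|$. By (\ref{safe}), the pairs listed in (\ref{contain}) occur in no clash, so they are retained.

\medskip
{\bf Step 3}. Put $P_a=R'_a\cup\Delta$ and $Q_b=C'_b\cup\Delta$. Then $\Gamma^{c-\ell(a)}\subset P_a$ and $\Gamma^{c-\ell(b)}\subset Q_b$. Hence $\Gamma_aP_a$ and $\Gamma_bQ_b$ contain $\Gamma^c$. Also
$$\Gamma_bP_a=\Gamma_bR'_a\cup\Gamma_b,\qquad\Gamma_aQ_b=\Gamma_aC'_b\cup\Gamma_a .$$
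By (\ref{safe}), $\Gamma_b$ is disjoint from $(\Gamma_aC_b)^-$, and $\Gamma_a^-$ is disjoint from $\Gamma_bR_a$. By (\ref{girth}), $\Gamma_b\cap\Gamma_a^-=\Delta$. Together with (\ref{disjoint}), this gives
$$\Gamma_bP_a\cap(\Gamma_aQ_b)^-=\Delta\qquad\mbox{for all } a,b\in I .$$
Taking $b=a$ shows that $(\Gamma_aP_a,\Gamma_aQ_a)$ is admissible.

The same two disjointness statements show that $Z_{ab}$ does not meet $\Gamma_b\cup\Gamma_a^-$. So the $u_{ab}$ pairs counted above lie outside $\Gamma_bP_a\cup(\Gamma_aQ_b)^-$, and
$$|\Gamma_bP_a|+|\Gamma_aQ_b|\le n^2+n-u_{ab}.$$
Recall that $|P_a|=n+|R'_a|$ and $|Q_b|=n+|C'_b|$. Using (\ref{cost}), (\ref{sizes}) and (\ref{H}) in turn, we get
\begin{align*}
\sum_a\varphi(P_a)+\sum_b\varphi(Q_b)
&=\sum_{a,b}\big(|\Gamma_bP_a|+|\Gamma_aQ_b|\big)-m\sum_a|P_a|-m\sum_b|Q_b|\\
&\le m^2(n^2-n)-\sum_{a,b}u_{ab}-m\sum_a|R'_a|-m\sum_b|C'_b|\\
&\le m^2(n^2-n)+|H|-m\sum_a|R_a|-m\sum_b|C_b|\\
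&=m\big(\varphi(P)+\varphi(Q)\big)+|H|-m^2\big(n^2+n-|P|-|Q|\big)\\
&\le m\big(\varphi(P)+\varphi(Q)\big).
\end{align*}
This completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $k\ge2$, and let $\Gamma=(V,E)$ be a reflexive relation with finite degrees and girth at least $2k-1$. For any integers $\mu_2\ge\cdots\ge\mu_k\ge0$, there is $v\in V$ with
$$\sum_{j=2}^k\mu_j\,|\Gamma^j(v)\setminus\Gamma^{j-1}(v)|\ge(\mu_2+\cdots+\mu_k)(|\Gamma(v)|-1).$$
\end{theorem}

\begin{proof}
Suppose not. Then $m>0$ and $\Gamma$ is deficient. Passing to a subrelation does not lower the girth, so by Proposition \ref{reduce} we may assume that $\Gamma$ is finite and satisfies (\ref{decrease}). A set with empty boundary is its own image, so $\varphi(\Gamma(X))\le\varphi(X)$ for every $X\subset V$.

Deficiency implies $\partial(v)\ne\emptyset$ for every $v$, so $\Gamma$ has a cycle. Let $(y,x)$ be an arc of this cycle.

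As the girth exceeds $2c$, the pair $(\Gamma^c,\Gamma^c)$ is admissible by (\ref{girth}). Choose an admissible pair $(P,Q)$ minimizing $\varphi(P)+\varphi(Q)$, and take $P_a,Q_a$ as in Lemma \ref{shift}. For all $a\in I$ and $v\in V$, we have
$$\varphi(\Gamma_a(P_a(v)))\le\varphi(P_a(v)),\qquad\varphi(\Gamma_a(Q_a(v)))\le\varphi(Q_a(v)).$$

The first inequality is strict for $v=x$. Indeed, $x\in\Gamma(y)\subset\Gamma_a(Q_a(y))$, so admissibility gives $y\notin\Gamma_a(P_a(x))$. Thus $P_a(x)$ contains $x$ but not $y$. The cycle leads from $x$ to $y$, so $\partial(P_a(x))\neq\emptyset$, and (\ref{decrease}) applies.

Summing over $v$ and $a$, we obtain
$$\sum_{a\in I}\big(\varphi(\Gamma_aP_a)+\varphi(\Gamma_aQ_a)\big)<\sum_{a\in I}\big(\varphi(P_a)+\varphi(Q_a)\big)\le m\big(\varphi(P)+\varphi(Q)\big).$$
So one of the $m$ admissible pairs $(\Gamma_aP_a,\Gamma_aQ_a)$ contradicts the choice of $(P,Q)$.
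\end{proof}

The inequality is sharp. For $s\ge1$, take the integers modulo $1+s(g-1)$, with $\Gamma(x)=\{x,x+1,\ldots,x+s\}$. The girth is $g$, and all spheres of radius $1,\ldots,g-1$ have $s$ elements.

\begin{corollary}\label{ball}
Let $\Gamma=(V,E)$ be a reflexive relation with finite degrees and girth $g$, and let $0\le k\le(g+1)/2$ be an integer. Then some $v\in V$ satisfies
$$|\Gamma^k(v)|\ge1+k(|\Gamma(v)|-1).$$
In particular, Conjecture \ref{conj} holds for $g\le5$.
\end{corollary}

\begin{proof}
The cases $k\le1$ are trivial. Otherwise apply Theorem \ref{main} with all weights equal to $1$. For the last statement, note that $g-2\le(g+1)/2$ when $g\le5$.
\end{proof}

We next deduce the Behzad--Chartrand--Wall conjecture for girth $5$, under weaker degree assumptions.

\begin{corollary}
Let $\Gamma=(V,E)$ be a finite loopless relation of girth at least $5$, with $|\Gamma(x)|\ge r$ and $|\Gamma^-(x)|\ge s$ for all $x\in V$. Then $|V|\ge1+3r+s$.
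\end{corollary}

\begin{proof}
Put $\Phi=(V,E\cup\Delta)$. By Corollary \ref{ball}, $|\Phi^3(v)|\ge1+3r$ for some $v$. By (\ref{girth}), this ball is disjoint from $\Gamma^-(v)$.
\end{proof}

Thus a directed graph on $n$ vertices, with all indegrees and outdegrees at least $n/4$, has a directed cycle of length at most $4$.

\begin{corollary}
Let $\Gamma=(V,E)$ be a finite loopless relation of girth $g$, with all degrees at least $r\ge1$. Put $\Phi=(V,E\cup\Delta)$, $a=\lfloor(g-1)/2\rfloor$ and $b=\lceil(g-1)/2\rceil$. If $\Phi^a$ and $\Phi^b$ are regular, then $|V|\ge1+r(g-1)$.
\end{corollary}

\begin{proof}
By Corollary \ref{ball} and regularity, $\Phi^a$ and $\Phi^b$ have degrees at least $1+ar$ and $1+br$ respectively. By (\ref{girth}), $\Phi^a\cap(\Phi^b)^-=\Delta$. Hence
$$|V|^2\ge|\Phi^a|+|\Phi^b|-|V|\ge|V|\big(1+r(g-1)\big),$$
as required.
\end{proof}

All powers of a point-transitive relation are regular, so this corollary contains the theorem of \cite{H81} on the Caccetta--H\"aggkvist conjecture.

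\end{document}
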